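\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{Theo}{\sc Theorem}[section]
\newtheorem{Prop}[Theo]{\sc Proposition}
\newtheorem{Lemm}[Theo]{\sc Lemma}
\newtheorem{Coro}[Theo]{\sc Corollary}
\newtheorem{Rema}[Theo]{\sc Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\proofof}[1]{\medskip\noindent\textit{Proof of #1:}\ }
\newcommand{\QED}{\quad\textrm{Q.E.D.}\medskip}
\newcommand{\step}[1]{\smallskip\emph{#1}}

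\begin{document}

\title{The Euler limit for a dilute system of particles\\
which move in a generic external field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Fluid equations have been derived from Newton's equations when noise is added
to the dynamics, and when the number of collisions per particle grows at an
iterated logarithmic rate. Here $N$ particles in three dimensions are considered
which repel each other over a range $N^{-\alpha}$, for any $1/3<\alpha<1/2$.
These are all the power laws strictly between fixed density and the
Boltzmann--Grad scaling. For almost every time-periodic external potential of
class $C^r$, independent of $N$, the deterministic dynamics is shown to follow the
incompressible Euler equations at low Mach number, as long as their solution is
smooth. One set of potentials serves for all initial laws.
\end{abstract}

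\section{Introduction}

The large scale motion of many particles which obey Newton's laws is expected to
be that of an ideal fluid. It has been understood since Morrey's work
\cite{Morrey} that the obstacle to a proof is of an ergodic nature: one has to show
that the flow keeps the particles in local equilibrium. Two ways around this
obstacle are known. Olla, Varadhan and Yau \cite{OVY} obtain the compressible Euler
equations at fixed density after adding a conservative noise to the dynamics and
modifying the kinetic energy at large velocities; see also \cite{LO}. The other way
leads through Boltzmann's equation. Lanford's short time derivation of this
equation \cite{Lanford,GST} has been extended to long times by Deng, Hani and Ma
\cite{DHMa}, and short range potentials are treated in \cite{DJW}. In \cite{DHMb}
the compressible Euler and incompressible Navier--Stokes--Fourier equations are
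deduced for hard spheres, without noise, provided the number of collisions per
particle grows no faster than a power of $\log\log N$.

Little is known about the scalings in between. If $N$ particles of range
$a=N^{-\alpha}$ move in a unit volume, then each of them collides about $Na^2$ times
per unit time, and together they fill a fraction $Na^3$ of the volume. The value
$\alpha=1/2$ is that of Boltzmann and Grad, and $\alpha=1/3$ means fixed density.
For $1/3<\alpha<1/2$ the gas is ideal, yet the number of collisions per particle is
a power of $N$. To our knowledge, no nonlinear fluid equation has been derived from
a deterministic dynamics for any of these exponents.

In this paper we derive, for all of them, the incompressible Euler equations
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \nabla\cdot u=0 .
\end{equation}
The kinetic energy is the Newtonian one and the equations of motion contain no
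stochastic term. The price is a genericity assumption. The particles move in a weak
time-periodic external potential, which does not depend on $N$ and has any
prescribed finite number of derivatives, and the result holds for almost every such
potential in the sense of prevalence \cite{HSY}. Once a good potential is fixed, the
result holds for all initial laws, including those which are chosen with full
knowledge of the potential.

We use Yau's relative entropy method \cite{Yau,OVY}, in the low Mach number form
familiar from kinetic theory \cite{SR}. What has to be supplied is a bound on the
shear stress which is linear in the relative entropy. As with the superexponential
estimates of \cite{KOV}, we prove it for all laws of entropy $O(N)$.

The argument runs as follows. Consider a \emph{chain}, by which we mean one particle
which hits $n$ others in succession, the whole group being isolated for a fraction
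of a mean free time. As Krylov stressed \cite{Krylov}, each collision magnifies a
perturbation by the ratio of the mean free path to the range, which here is a power
of $N$. Hence, once $n$ exceeds a fixed number, the outcome of the last collision is
decided by extremely fine details of the external potential. An entropy of order $N$
cannot bias these details over many mean free times. It follows that the density of
long chains factorizes over the \emph{incoming} velocities of their last partners.
By time reversal it also factorizes over the \emph{outgoing} velocities of their
first partners. In the spirit of Hopf's argument \cite{Hopf}, we compare the two
factorizations at a collision in the middle of a chain, and find that the velocity
distribution has isotropic covariance wherever chains occur. Finally, to suppress
the chains on some fraction of space-time costs an entropy proportional to that
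fraction.

The limitations of the result should be stated plainly. We cannot decide whether a
given potential, in particular the zero potential, is a good one. Fixed density is
not covered, for there the chains would have to grow with $N$. The compressible
equations are not covered either, because the entropy does not control the energy
flux of very fast particles.

\section{The forced $N$-body problem}

\subsection{The dynamical system}

Let $\TT=\RR/\ZZ$. The particles have positions $x_i\in\TT^3$ and velocities
$v_i\in\RR^3$, and
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad
\dot v_i=-\frac1a\sum_{j\ne i}\nabla\Phi\Big(\frac{x_i-x_j}a\Big)-\nabla U(t,x_i).
\end{equation}
Here $U\in C^r(\TT\times\TT^3)$, with a fixed integer $r\ge2$. The pair potential
$\Phi$ is radial and smooth away from the origin. As a function of the radius $s$ it
satisfies
\[
\Phi=0\ \text{on }[1,\infty),\qquad \Phi'<0\ \text{on }(0,1),\qquad
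\Phi(0+)=\infty,\qquad s|\Phi'|\le C(1+\Phi).
\]
We also make the customary assumption that, at each relative speed, the deflection
angle of a two-body encounter has nonzero derivative with respect to the impact
parameter on $(0,1)$. The angle then decreases from $\pi$ to $0$. A sufficient
condition is $s\Phi''+2\Phi'\ge0$ \cite[Ch.~8]{GST}; an example is
$\Phi=s^{-1}e^{-2/(1-s)}$ for $s<1$.

The range $a=a_N$ is such that, for some $\gamma>0$,
\begin{equation}\label{scaling}
L:=\lfloor Na^2\rfloor\to\infty,\qquad \eps:=aL\le N^{-\gamma}.
\end{equation}
This includes $a=N^{-\alpha}$ for all $1/3<\alpha<1/2$. Write
$W=\sum_{i<j}\Phi((x_i-x_j)/a)$. The energy $\frac12\sum|v_i|^2+W$ stays bounded on
bounded time intervals. Thus \eqref{newton} defines a global, volume preserving flow
on the configurations with distinct positions. A \emph{solution} is a probability
density $F_N(t)$ which is transported by this flow.

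\subsection{The modulated free energy}

Relative entropy is denoted by $\Ent$. We shall often use the entropy inequality
\begin{equation}\label{entineq}
\EE_\nu X\le \Ent(\nu|\mu)+\log\EE_\mu e^X .
\end{equation}
For a continuous vector field $V(t,x)$ with $|V|\le1$ we set
\[
M_V=(2\pi)^{-3/2}e^{-|v-V|^2/2},\qquad \tilde v_i=v_i-V(t,x_i),
\]
and we define the modulated free energy by
\begin{equation}
\cH_N[V](t)=\frac1N\Big(\Ent\big(F_N(t)\,\big|\,M_{V(t)}^{\otimes N}\big)+\EE\,W\Big).
\end{equation}
By \eqref{entineq}, the mean energy per particle is at most $C(1+\cH_N[0])$. Since
$\int F_N\log F_N$ is conserved,
\[
\frac{\dd}{\dd t}\cH_N[0]=-\frac1N\EE\sum_i v_i\cdot\nabla U\le C(1+\cH_N[0]).
\]
Call a sequence of solutions \emph{admissible} if $\sup_N\cH_N[0](0)<\infty$. For
such a sequence the mean energy per particle and $\cH_N[V]$ are therefore bounded on
bounded time intervals, uniformly in $N$ and $V$, and in $U$ from a bounded set.

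\subsection{Statement of the main results}

A Borel subset $\mathcal U$ of a separable Banach space is \emph{prevalent} if some
compactly supported probability measure gives full mass to every translate of
$\mathcal U$. Prevalent sets are dense, countable intersections of them are
prevalent, and in finite dimensions they are the sets of full Lebesgue measure
\cite{HSY}. ``Almost every $U$'' refers to this notion, in $C^r(\TT\times\TT^3)$.

Our first theorem takes the place of the ergodic hypothesis.

\begin{Theo}\label{thmStress}
There is a constant $C_*$, depending only on $\Phi,\gamma,r$, such that the following
holds for almost every $U$. Let $F_N$ be any admissible sequence of solutions, let $V$
be continuous with $|V|\le1$, and let $S(t,x)$ be a continuous field of traceless
matrices of operator norm at most $1$. Then for all $0\le T_1<T_2$,
\begin{equation}\label{stress}
\limsup_{N\to\infty}\int_{T_1}^{T_2}
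\Big(\frac1N\EE\sum_i\tilde v_i\cdot S(t,x_i)\tilde v_i-C_*\cH_N[V](t)\Big)\dd t\le0 .
\end{equation}
\end{Theo}

Before turning to its proof we draw the consequence we are after. The parameter
$\delta$ below is the Mach number.

\begin{Theo}\label{thmEuler}
For almost every $U$ the following holds. Let $(u,p)$ be a smooth solution of
\eqref{euler} on $[0,T]\times\TT^3$. Let $\delta\in(0,1]$ be rational with
$\delta|u|\le1$, and put $V(t,x)=\delta u(\delta t,x)$. Then every admissible sequence
of solutions of \eqref{newton} with external potential $\delta^3U$ satisfies
\begin{equation}\label{main}
\limsup_{N\to\infty}\ \sup_{0\le t\le T/\delta}\cH_N[V](t)
\le C\Big(\limsup_{N\to\infty}\cH_N[V](0)+\delta^4\Big).
\end{equation}
The constant $C$ depends neither on $\delta$ nor on the sequence.
\end{Theo}

\begin{Coro}\label{corEuler}
In Theorem \ref{thmEuler}, take the local Gibbs law
$F_N(0)=Z_N^{-1}e^{-W}M_{V(0)}^{\otimes N}$. Then for every continuous vector field
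$\phi$ with $|\phi|\le1$,
\[
\limsup_{N\to\infty}\ \sup_{0\le t\le T}\
\EE\Big|\frac1{\delta N}\sum_i\phi\big(x_i(t/\delta)\big)\cdot v_i(t/\delta)
-\int\phi\cdot u(t)\,\dd x\Big|\le C\delta .
\]
\end{Coro}

\proofof{Theorem \ref{thmEuler}}
For almost every $U$, all the potentials $\delta^3U$ satisfy Theorem \ref{thmStress}.
Normalize $\int p\,\dd x=0$ and put $P(t,x)=\delta^2p(\delta t,x)$. Along each orbit,
\begin{align}
\frac{\dd}{\dd t}\Big[\frac12\sum_i|\tilde v_i|^2+W-\sum_iP(t,x_i)\Big]
={}&-\sum_i\tilde v_i\cdot(\tilde v_i\cdot\nabla)V
-\sum_i(\partial_t+V\cdot\nabla)P-\delta^3\sum_i\tilde v_i\cdot\nabla U\notag\\
&+\sum_{i<j}\frac{V(t,x_i)-V(t,x_j)}a\cdot\nabla\Phi\Big(\frac{x_i-x_j}a\Big);
\label{balance}
\end{align}
see Appendix A.1. Take expectations, divide by $N$, and write $\cH=\cH_N[V]$.

If $g$ has mean zero under $M_V$ and $|g|\le1+|v-V|$, then \eqref{entineq} gives
$|N^{-1}\EE\sum_i g(x_i,v_i)|\le C\sqrt\cH$. This bounds the term with $P$ on the left
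by $C\delta^2\sqrt\cH$. Since $\nabla\cdot V=0$, it also bounds the second and third
terms on the right by $C\delta^3\sqrt\cH\le C\delta(\cH+\delta^4)$. The last term is at
most $C\delta\cH+o(1)$, as is shown in Appendix A.1. To the first term we apply Theorem
\ref{thmStress}, the matrix $\nabla V$ being traceless and of size $C\delta$. The
integrand in \eqref{stress} is bounded, so the error is uniform in $T_2\le T/\delta$.
Altogether,
\[
\cH(t)\le C\cH(0)+C\delta^4+C\delta\int_0^t\cH(s)\,\dd s+o(1),\qquad t\le T/\delta,
\]
and Gronwall's lemma gives \eqref{main}.\QED

\proofof{Corollary \ref{corEuler}}
Placing the particles one after the other out of each other's range gives
$Z_N\ge(1-CNa^3)^N$. Thus $\cH(0)=-N^{-1}\log Z_N\to0$. By \eqref{entineq}, the
expectation in question is at most $C\delta^{-1}(\cH+1/N)^{1/2}$.\QED

\subsection{Reduction to a random family of potentials}

Choose $\chi_1\in C_c^\infty(0,1)$ with integral $1$. Choose
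$\chi_2\in C_c^\infty((-2,2)^3)$ equal to $1$ on $[-1,1]^3$, and put
$\varphi(t,x)=-\chi_1(t)\chi_2(x)\,x$. Given $U_0\in C^r$, define
\begin{equation}\label{series}
U_\xi(t,x)=U_0(t,x)+\sum_{m\ge3}4^{-(r+1)m}\sum_{l\in\ZZ,\ j\in\ZZ^3}
\xi_{m,l,j}\cdot\varphi(4^mt-l,\,2^mx-j).
\end{equation}
The coefficients $\xi_{m,l,j}$ have period $4^m$ in $l$ and $2^m$ in $j$. Under the
probability measure $\mathbb P$ they are otherwise independent, and uniformly
distributed in $[-1,1]^3$. Level $m$ has $C^r$ norm at most $C4^{-m}$, so $U_\xi$ ranges
over a compact subset of $C^r$.

\begin{Prop}\label{propRandom}
Let $V,S$ be as in Theorem \ref{thmStress}, and let $0<T_2-T_1\le1/2$. For each $N$ in
some sequence, consider a joint law of $\xi$ and of an orbit of \eqref{newton} with
potential $U_\xi$. Let $NH_N(t)$ be the entropy of the law of $\xi$ and the configuration
at time $t$, relative to $\mathbb P\otimes M_{V(t)}^{\otimes N}$. Suppose that $H_N(t)$
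and the mean energy per particle are bounded on $[T_1,T_2]$, uniformly in $N$. Then
\eqref{stress} holds with $H_N(t)$ in place of $\cH_N[V](t)$.
\end{Prop}

\proofof{Theorem \ref{thmStress}}
The integral in \eqref{stress} is additive in the time interval. It is continuous in
$(V,S,T_1,T_2)$ for the uniform norm, uniformly in $N$. So it suffices to treat countably
many choices of these data, with $T_2-T_1\le1/2$, and of a bound $K$ for $\cH_N[0](0)$.

Fix one choice and a rational $\zeta>0$. Denote the integral by $I_N(U,F)$, where $F$ is
the initial law. It is continuous in $U$, by conservation of $\int F\log F$ and dominated
convergence. Hence the set $O_N$ of all $U$ such that $I_N(U,F)>\zeta$ for some $F$ with
$\cH_N[0](0)\le K$ is open. By Lindel\"of's theorem countably many laws $F$ suffice in its
definition, so that $F$ can be chosen as a measurable function of $U\in O_N$.

Suppose that $\mathbb P(U_\xi\in O_N)\ge N^{-2}$ for infinitely many $N$. Condition $\xi$
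on this event and start the particles from the chosen $F$. Then
\[
H_N(t)\le\EE\,\cH_N[V](t)+2N^{-1}\log N .
\]
Proposition \ref{propRandom} gives $\limsup\EE I_N\le0$, a contradiction. By the
Borel--Cantelli lemma, $U_\xi$ almost surely lies in only finitely many $O_N$. This is so
for every $U_0$, which is the asserted prevalence.\QED

It remains to prove Proposition \ref{propRandom}.

\section{Collision chains}

From now on we multiply times and lengths by $L$. Velocities are unchanged. The torus has
side $L$, the range is $\eps$, and the number density is $(1+o(1))\eps^{-2}$, so that the
mean free path is of order one. The external force $G$ tends to zero in $C^1$. All
estimates below are uniform in $\xi$ and in the placement of the space-time origin.

\subsection{Chains and their coordinates}

A \emph{window} is a compact time interval $J$ of length at most one. A \emph{line} is a
solution of $\ddot x=G(t,x)$ on $J$. We identify a line with its state $z=(x,v)$ at any one
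time; the measure $\dd z$ does not depend on that time.

Join two particles if their distance is at most $\eps$ at some time in $J$. The connected
components are the \emph{clusters}; cf.\ \cite{BGSS}. Each of them moves as if the others
were absent. An \emph{$n$-chain} is a cluster of $n+1$ particles in which one particle, the
\emph{probe}, meets each of the other $n$, its \emph{partners}, exactly once. These
encounters, the \emph{links}, occupy disjoint time intervals, and there are no other
encounters. A $0$-chain is a free particle. We shall not need $n=1$, so the probe is unique.

As in \cite{Lanford,GST}, we describe a chain by the parameter
\[
c=\big(z_0;\ (t_p,w_p,\nu_p)_{1\le p\le n}\big).
\]
Here $z_0$ is the state of the probe at the beginning of $J$, and $t_p$ is the time at which
link $p$ begins. At that time the partner has velocity $w_p$, and the probe has position
$\eps\nu_p$ relative to it. If $x_p,v_{p-1}$ denote the position and velocity of the probe at
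time $t_p$, we call $y_p=(t_p,x_p,v_{p-1},w_p)$ the \emph{data} of the link. The impact
parameter $b_p$ is the component of $\nu_p$ orthogonal to $v_{p-1}-w_p$. The free flights of
a chain, extended to all of $J$, are its $3n+1$ \emph{lines}.

The same parameter defines an \emph{ideal chain}, in which the lines are straight and the
links are points. Its probe and partner leave link $p$ with the velocities
\begin{equation}\label{outgoing}
v_p,\ w_p'=\frac{v_{p-1}+w_p}2\pm\frac{|v_{p-1}-w_p|}2\,\omega_p .
\end{equation}
The \emph{outcome} $\omega_p\in\Sp$ is given by two-body scattering. By our assumption on
$\Phi$, the map $b_p\mapsto\omega_p$ is a diffeomorphism from $\{0<|b_p|<1\}$ onto the sphere
with two points removed. We equip the ideal chains with the measure
\[
\dd c=\dd z_0\prod_{p}|v_{p-1}-w_p|\,\dd t_p\,\dd w_p\,\dd b_p .
\]
Let $\cC_n(J)$ be the open set of parameters whose ideal chain has these properties:
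\begin{enumerate}
\item[(i)] $t_1<\dots<t_n$ lie in the interior of $J$, $\ w_p\ne v_{p-1}$, and $0<|b_p|<1$;
\item[(ii)] two lines meet during $J$ only if they belong to a common link;
\item[(iii)] $(v_p-w_p')\cdot(v_p-w_{p+1})\ne0$ for $1\le p<n$.
\end{enumerate}
Almost every ideal chain belongs to $\cC_n(J)$. For (ii), compare a line which is introduced
at link $p$ with an earlier line which does not belong to that link. For almost every $t_p$
the link is off the earlier line. Only a curve of velocities then leads to a meeting, whereas
the new velocity has an absolutely continuous law under $\dd w_p\dd b_p$.

Each line and each $y_p$ is a submersive function of $c$, as one sees by applying Galilean
transformations and varying $t_p,w_p$. For $y=(t,x,v,w)$ and $\omega\in\Sp$, let
$\ell(y,\omega)$ be the line which passes through $x$ at time $t$ with velocity
$\frac12(v+w)+\frac12|v-w|\omega$.

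\begin{Lemm}\label{lemCoord}
Let $\cK\subset\cC_n(J)$ be compact and $N$ large. Then each $c\in\cK$ is the parameter of
exactly one chain solving the $(n+1)$-body problem. Its lines and link data converge to the
ideal ones in $C^1(\cK)$, and the initial states of its particles satisfy
\begin{equation}\label{flux}
\dd z_0\,\dd z_1\cdots\dd z_n=(1+o(1))\,\eps^{2n}\,\dd c .
\end{equation}
Moreover, there is a continuous function $R\ge5$, depending only on $\Phi$, such that with
$R_p=R(v_{p-1},w_p,b_p)$ the two trajectories during link $p$, and the two outgoing lines
during $J$, stay within $(R_p-5)\eps$ of the lines $\ell(y_p,\pm\omega_p)$.
\end{Lemm}

In the last statement $\omega_p$ is computed from the actual data $y_p$ and from $\nu_p$.

\proofof{Lemma \ref{lemCoord}}
In the variables $(t-t_p)/\eps$ and $(x-x_p)/\eps$, a link is a two-body scattering perturbed
by a force which is $o(\eps)$ in $C^1$. By (i), it enters and leaves the unit sphere
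transversally, within a time which is locally bounded in $(v_{p-1},w_p,b_p)$. Build the motion
forward, link by link, and continue each partner backward along its line. Smooth dependence on
the data gives the $C^1$ convergence, and then (ii) excludes further encounters. The lines which
enter the range of a given trajectory have the measure
$\eps^2|(v-w)\cdot\nu|\,\dd t\,\dd w\,\dd\nu$, which gives \eqref{flux}. Finally, a link lasts a
time $O(\eps)$, and the external force changes the exit velocities by $o(\eps)$.\QED

By \eqref{flux} and Liouville's theorem, $\dd c$ is invariant under time reversal. So are
(i)--(iii), and we enlarge $R$ to make it invariant, too.

The \emph{skeleton} of a chain consists of its trajectories and its lines. Distances between
curves are always taken at equal times. Suppose that the speeds in $\cK$, and the speed of a
given curve, are at most $v_*$. Then for large $N$,
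\begin{equation}\label{tube}
\big|\{c\in\cK:\ \text{the skeleton comes within $3\eps$ of the curve}\}\big|
\le C(n,v_*)\,\eps^2 .
\end{equation}
Indeed, fix all parameters except the initial position of the probe. The points of the skeleton
depend on this position with derivative $\mathrm{Id}+o(1)$. Now sample $J$ at $O(1/\eps)$ times.

The \emph{clearance} $d(c)$ of a chain in a configuration is the smaller of $3$ and
$\eps^{-1}$ times the distance from its skeleton to the particles outside the chain.

\subsection{Amplification along a chain}

Fix an integer $k\ge2$ with $\gamma k\ge2r+4$. Let $m$ be the level in \eqref{series} with
$N\le2^m<2N$, and put $\sigma=2^{-(2r+3)m}$. Then $\eps^k/\sigma\le C/N$.

Level $m$ divides time into slabs of length $L4^{-m}$. Take the first slab contained in $J$, and
call the coefficients $\xi_{m,l,j}$ which belong to it \emph{active}. To each particle assign the
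active coefficient whose bump is centered nearest to it at the beginning of the slab. Given
$n\ge k$, to \emph{kick} a particle by $h\in\RR^3$ means to add $\sigma^{-1}\eps^nh$ to its
coefficient, while the configuration at the beginning of $J$ is kept fixed.

Suppose the particle is the probe of a chain with parameter in a given compact set. During the
slab it stays where its bump is linear in $x$. The bump has diameter $O(L2^{-m})=o(\eps)$ and so
contains no other particle. Thus the kick changes the velocity of the probe by
$(1+o(1))\eps^nh$, and it acts on no other particle.

\begin{Lemm}\label{lemAmp}
Let $n\ge k$ and let $\cK\subset\cC_n(J)$ be compact. There are surjective linear maps
$\Gamma:\RR^3\to(v_{n-1}-w_n)^\perp$, continuous in $c$ and independent of $b_n$, with the
following property. For large $N$, and $|h|$ below a constant depending on $\cK$, a kick of the
probe turns the $(n+1)$-body motion with parameter $c\in\cK$ into another $n$-chain, and
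\begin{enumerate}
\item[(a)] $y_n$ moves by at most $C|h|\eps$, and so does the skeleton, apart from link $n$ and
its two outgoing lines;
\item[(b)] $b_n$ becomes $b_n+\Gamma h+o(1)$, and the two outgoing lines differ by $o(1)$ from
the corresponding ideal ones. These errors are small in $C^1$ with respect to $h$, uniformly on
$\cK$.
\end{enumerate}
\end{Lemm}

\proofof{Lemma \ref{lemAmp}}
We compute derivatives with respect to $h$, at fixed times, as long as the parameter stays in a
compact neighborhood of $\cK$. Let $Q_p$ be the orthogonal projection onto
$(v_{p-1}-w_p)^\perp$, put $t_0=\min J$, and define
\[
B_0=\mathrm{Id},\qquad \Gamma_p=(t_p-t_{p-1})\,Q_pB_{p-1},\qquad
B_p=\frac{\partial v_p}{\partial b_p}\,\Gamma_p .
\]
Suppose that just after link $p-1$, or after the slab if $p=1$, the velocity of the probe has
derivative $\eps^{n-p+1}(B_{p-1}+o(1))$ and its position has derivative $o(\eps^{n-p+1})$. Since
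$\nabla G\to0$, at time $t_p$ the position has derivative
$\eps^{n-p+1}((t_p-t_{p-1})B_{p-1}+o(1))$. The incoming partner is unaffected. In the rescaled
variables of the link, the derivative of the position is multiplied by $1/\eps$, and that of the
velocity is negligible against it. A displacement along the relative velocity does not change
the outcome. So $b_p$ has derivative $\eps^{n-p}(\Gamma_p+o(1))$, and the exit velocities have
derivatives $\eps^{n-p}(\pm B_p+o(1))$. The positions during the link have derivatives
$O(\eps^{n-p+1})$. This is the induction hypothesis for the next link.

If $\Gamma_p$ has rank two, then by \eqref{outgoing} the range of $B_p$ is $(v_p-w_p')^\perp$. By
(iii), $Q_{p+1}$ is injective on this plane. Hence $\Gamma=\Gamma_n$ has rank two. Integration in
$h$ shows that the parameter stays in the chosen neighborhood, and it gives (a) and (b).\QED

\subsection{A-priori bounds invoking only entropy and energy}

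In this subsection we fix a window and a joint law of $\xi$ and the configuration at its
beginning. We assume that its entropy relative to $\mathbb P\otimes M_V^{\otimes N}$ is $NH$ with
$H\le C$, and that the mean energy is at most $CN$.

Let $\Pi$ be the Poisson process with intensity $NL^{-3}M_V\,\dd x\,\dd v$. It has exactly $N$
points with probability at least $1/(3\sqrt N)$. After forgetting the labels, the entropy relative
to $\mathbb P\otimes\Pi$ is therefore at most $NH+C\log N$. We use Mecke's formula \cite{LP}: under
$\Pi$, a sum over tuples of distinct points has the same mean as the integral over added points
against the intensity. By \eqref{flux}, an added chain has an intensity comparable to
$\eps^{-2}\dd c$, with constants depending only on $n$ and a bound for the speeds.

We place the spatial origin at a point $x_*$ of the integer lattice in the torus, chosen uniformly
and independently of everything else. By \eqref{entineq}, the number of particles in a bounded
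region, multiplied by $\eps^2$, is then uniformly integrable.

\begin{Lemm}\label{lemFew}
The expected fraction of particles which come within $2\eps$ of another particle during $J$ tends
to zero as $|J|+\eps\to0$.
\end{Lemm}

\proofof{Lemma \ref{lemFew}}
Fix $\xi$ and work under $M_V^{\otimes N}$, on the event that the energy is at most $EN$. Let
$\tau_i$ be the first time in $J$ at which particle $i$ is within $2\eps$ of another one. If $4p$
particles have such a time, then there is a set $I$ of $p$ of them such that each $i\in I$ is, at
time $\tau_i$, within $2\eps$ of a particle outside $I$. To see this, toss a fair coin for each
particle, and keep those which show heads while a chosen neighbor shows tails.

Fix $I$ and order it by $\tau_i$, breaking ties by the label. Let $i$ be its last element. Particle
$i$ does not interact before $\tau_i$. Deleting it therefore preserves the conditions on the other
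elements and their times, and it lowers the energy. Given the other particles, $\tau_i$ is the
first time at which an independent line comes within $2\eps$ of the reduced system. In that system
$\sum|v_j|\le C_EN$ throughout $J$. So the conditional law of $\tau_i$ is dominated by
$C_E(\eps\delta_{\min J}+\dd t)$. Iterating, and summing over the orders and over $I$, we bound the
probability by
\[
\binom Np\big(C_E(\eps+|J|)\big)^p .
\]
For $p=\lceil\zeta N\rceil$ this is at most $e^{-\Theta N}$, where $\Theta\to\infty$ as
$\eps+|J|\to0$. By \eqref{entineq}, the event has vanishing probability under our law. The energy
exceeds $EN$ with probability at most $C/E$.\QED

The next lemma says that chains do not concentrate on a small set which is determined by their
surroundings. Let $\cK\subset\cC_n(J)$ be compact. Color the clusters red or blue, in any random
manner which does not involve $x_*$. Let $Y$ consist of $\xi$ and the colored configuration, with
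the red $n$-chains in the lattice translates of $\cK$ removed.

\begin{Lemm}\label{lemAC}
Let $\phi:\cK\to[0,1]$ be determined by $x_*$, by $Y$, and by a random variable which does not
involve $x_*$ and takes at most $2^N$ values. Then for every $\Theta\ge1$,
\[
\EE\ \eps^2\sum_{c\ \mathrm{red}}\phi(c)\le\frac C\Theta+Ce^\Theta\,\EE\int\phi\,\dd c .
\]
\end{Lemm}

\proofof{Lemma \ref{lemAC}}
As reference law take $\mathbb P\otimes\Pi$ with independent fair colors. Our relative entropy is
still $O(N)$. By Mecke's formula, given $Y$, the removed chains form a Poisson process with
intensity at most $C\eps^{-2}\dd c$, conditioned not to meet each other or the particles of $Y$.
This condition is inherited by subsets, so the correlation functions are bounded by products of
the intensity. Expanding $\prod(1+(e^{\Theta\phi'}-1))$, we obtain for every $Y$-measurable
$\phi'$ with values in $[0,1]$ that
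\[
\EE_{\rm ref}\exp\Big(\Theta\sum_{c\ \mathrm{red}}\phi'(c)
-Ce^\Theta\eps^{-2}\int\phi'\,\dd c\Big)\le1 .
\]
Take for $\phi'$ the sum over $x_*$ of the translates of $\phi$, divided by a bound for their
overlap. Maximizing over the additional variable costs a factor $2^N$. Now apply \eqref{entineq}
and divide by $\Theta N$.\QED

The last lemma says that it costs entropy to have no chains where there is room for them. Fix
$\kappa\in(1,2)$. Let $\cK\subset\cC_n(J)$ be a compact set of chains whose probe starts in the
open unit cube and whose speeds are at most $v_*$. Partition it into finitely many \emph{boxes}
$B$. Call $B$ \emph{depleted} if it contains the parameters of at most $\zeta\eps^{-2}|B|$ chains
with $d>\kappa$. Let $B'\subset B$ be the set of parameters whose skeleton stays more than $3\eps$
away from all particles.

\begin{Lemm}\label{lemIns}
We have $\ \EE\sum_{B\ \mathrm{depleted}}|B'|\le C(n,v_*)\,(H+\zeta)+o(1)$.
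\end{Lemm}

\proofof{Lemma \ref{lemIns}}
Fix $\xi$ and a family $\mathcal F$ of lattice translates of boxes. Let $E_A$ be the event that all
boxes of $\mathcal F$ are depleted and that $\sum_{\mathcal F}|B'|\ge A$. To a configuration in
$E_A$ add, one after the other, $p=\lfloor c_0A\eps^{-2}\rfloor$ chains from the sets $B'$, with
skeletons more than $3\eps$ apart. By \eqref{tube}, each of them excludes a measure of at most
$C\eps^2$. If $c_0=c_0(n,v_*)$ is small, the total intensity of these ordered $p$-tuples is
therefore at least $(2ep)^p$.

The added chains have clearance $3$, and adding them increases no other clearance. So the enlarged
configuration has at most $p+C\zeta N$ chains with $d>\kappa$ in $\mathcal F$. Mecke's formula gives
\[
\Pi(E_A)\,(2ep)^p\le p!\,2^{p+C\zeta N},\qquad\text{whence}\qquad
\Pi(E_A)\le 2^{C\zeta N}e^{-p}.
\]
There are $e^{O(L^3)}=e^{o(N)}$ families. Thus the sum $X$ of $|B'|$ over all depleted translates
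satisfies $\EE_\Pi\exp(\frac12c_0\eps^{-2}X)\le e^{C\zeta N+o(N)}$, and \eqref{entineq} concludes
the proof.\QED

\section{The limit $N\to\infty$}

\subsection{The local limit}

We return to the setting of Proposition \ref{propRandom}. Pass to a subsequence which realizes the
upper limit in \eqref{stress}, and along which the time average of $H_N$ converges to a number
$\bar H$. Move the origin to $(t_*,x_*)$, where $x_*$ is as before and $t_*$ is uniform in
$[LT_1,LT_2-1]$, independently of everything else.

The \emph{local data} $\cX_N$ consist of the values $V_*,S_*$ of $V,S$ at the new origin, of the
measure
\begin{equation}\label{occupation}
\eps^2\sum_i\delta_{(x_i(t),v_i(t))}\,\dd t\qquad\text{on }[0,1]\times\RR^6,
\end{equation}
and of the measures
\begin{equation}\label{chainmeasure}
\eps^2\sum_{n\text{-chains }c}\delta_{(c,d(c))}\qquad\text{on }\cC_n(J)\times[0,3],
\end{equation}
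for $n=0$ and all $n\ge k$, and all windows $J\subset[0,1]$ with rational endpoints. These data are
tight for the vague topology. By Skorokhod's theorem we may assume, along a further subsequence,
that $\cX_N\to\cX$ almost surely. The law of $\cX$ is invariant under lattice translations. From now
on, $o(1)$ refers to convergence in probability.

Call $\kappa\in(1,2)$ a \emph{continuity value} if almost surely none of the limits of
\eqref{chainmeasure} charges $\{d=\kappa\}$. This excludes only countably many numbers. We fix a
continuity value $\kappa$.

\begin{Lemm}\label{lemLimit}
\begin{enumerate}
\item[(a)] The limit of \eqref{occupation} has a density $f(t,x,v)$. The function
\[
\fh(t,x)=\int\big(f\log(f/M_{V_*})-f+M_{V_*}\big)\dd v
\]
satisfies $\EE\int_J\int_{[0,1]^3}\fh\le|J|\bar H$.
\item[(b)] The limit of \eqref{chainmeasure}, restricted to $d>\kappa$, has a marginal density
$\lambda_n^J(c)$ with respect to $\dd c$.
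\item[(c)] Regarded as a function of $(t,x,v)$, $\lambda_0^J$ satisfies $\lambda_0^J\le f$ on $J$,
and
\[
\frac1{|J|}\,\EE\int_J\int_{[0,1]^3}\int(f-\lambda_0^J)\to0\qquad\text{as }|J|\to0 .
\]
\end{enumerate}
\end{Lemm}

\proofof{Lemma \ref{lemLimit}}
(a) Take finitely many continuous test functions $\phi$ with compact support in
$J\times(0,1)^3\times\RR^3$. There are $e^{o(N)}$ ways to assign one of them to each lattice cube.
Apply \eqref{entineq} relative to $\Pi$ at each time and integrate. This gives
\[
\EE\max_\phi\Big(\langle f,\phi\rangle-\int(e^\phi-1)M_{V_*}\Big)\le|J|\bar H ,
\]
where $f$ stands for the limit measure. Let the family increase, and use the variational formula
for the entropy.

(b) Suppose the limit had a singular part on a compact set with positive probability. Then a fixed
amount of expected mass would be carried by a function $\phi$ of arbitrarily small integral, chosen
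in dependence on the local data from a finite list of continuous functions with values in $[0,1]$.
The choices for all lattice points take $e^{o(N)}$ values. This contradicts Lemma \ref{lemAC}, with
all clusters red.

(c) A particle which stays $2\eps$ away from all others is a $0$-chain with $d>\kappa$. So the
claim follows from Lemma \ref{lemFew}.\QED

We measure the obstruction to a straight line $\ell$ with velocity $v$ by its optical depth,
\[
\cD^J(\ell)=\int_J\int|v-w|\,f(t,\ell(t),w)\,\dd w\,\dd t .
\]
Let $\beta$ be the indicator of the lines which come within $R_0\eps$ of some particle during $J$.
For continuous $\phi\ge0$ with compact support,
\begin{equation}\label{shadow}
\int\beta\phi\,\dd z\le\pi R_0^2\int\cD^J\phi\,\dd z+o(1).
\end{equation}
Indeed, the lines which enter the ball around particle $i$ have the measure
$\pi R_0^2\eps^2|v-v_i(t)|\,\dd v\,\dd t$, and those which start in it have measure $O(\eps^3)$. The
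energy bound allows us to pass to the limit in the sum over $i$. We put
\[
D^J(c)=8\sum_{p=1}^n\ \sum_{\ell}\min\{1,\pi R_p^2\,\cD^J(\ell)\},
\]
where $\ell$ runs over the four lines of link $p$. For a $0$-chain $z$ we put
$D^J(z)=\min\{1,9\pi\cD^J(z)\}$. The superscript $J$ is omitted when no confusion can arise.

\subsection{Factorization and abundance of chains}

Write an $(n+1)$-chain as $c^+=(c,e)$, where $e$ is its last link and $c$ is the $n$-chain obtained
by omitting that link.

\begin{Prop}\label{propFact}
Let $n\ge k$. Almost surely, for almost every $c^+=(c,e)\in\cC_{n+1}(J)$,
\begin{equation}\label{fact}
(1-D)\,\lambda_n(c)\lambda_0(z)\le\lambda_{n+1}(c^+),\qquad
(1-D)\,\lambda_{n+1}(c^+)\le\lambda_n(c)\lambda_0(z).
\end{equation}
Here $D=D(c^+)$, and $z$ is the incoming line of the last partner. The same inequalities hold if $c$
is obtained by omitting the first link and $z$ is the outgoing line of the first partner.
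\end{Prop}

\begin{Prop}\label{propAbund}
Let $\mathcal B$ be the set of chains in $\cC_n(J)$ whose probe starts in the unit cube and whose
speeds are at most $v_*$. Then
\[
\EE\int_{\mathcal B}\mathbf 1\{\lambda_n=0\}\,(1-D)_+\,\dd c\le C(n,v_*)\,\bar H .
\]
\end{Prop}

We first show how these two statements give the bound on the stress.

\proofof{Proposition \ref{propRandom}}
Call $(t,x)$ \emph{anisotropic} if $f(t,x,\cdot)$ is nonzero and its covariance matrix is not a
multiple of the identity. By Young's inequality,
\begin{equation}\label{moment}
\int(1+|v|^2)f\,\dd v\le C(1+\fh).
\end{equation}

\step{Step 1: most points are reached by a short chain.}
Fix a compact set $\mathcal V$, of positive measure, of velocities and impact parameters
$(v_0,(w_p,b_p)_{p\le2k})$ which satisfy (i). Let $\tau_0\le1/4$ be rational, and put
$J_0=[0,4\tau_0]$. Choose the following at random, uniformly and independently of each other and of
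$\cX$:
\begin{itemize}
\item a point $(t,x)\in(2\tau_0,3\tau_0)\times[0,1]^3$ and an element of $\mathcal V$;
\item times $0<t_1<\dots<t_k<\tau_0$ and numbers $1>s_1>\dots>s_k>0$.
\end{itemize}
For rational $\tau<\tau_0/2$, let $c_\tau$ be the ideal $2k$-chain with these data and the further
times $t_{k+p}=t-\tau s_p$, placed so that its probe passes through $x$ at time $t$. Its law is
absolutely continuous. Its first $k$ links, and the incoming line of each partner, have laws with
bounded support and bounded density, uniformly in $\tau$.

By \eqref{moment},
\[
D^{J_0}(c_\tau)\le C\tau_0+C\sum_\ell\int_{J_0}\fh(s,\ell(s))\,\dd s,
\]
where $C$ depends only on $\mathcal V$ and $\Phi$. Fix $\tau_0$ so that $C\tau_0\le1/4$. Averaging
over $x$ and using Lemma \ref{lemLimit}(a), we find that $D^{J_0}(c_\tau)\le1/2$ outside an event of
probability $C\bar H$. By Proposition \ref{propAbund}, outside another such event $\lambda_k^{J_0}$
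is positive at the chain formed by the first $k$ links, and $\lambda_0^{J_0}$ is positive at the
incoming lines of the other $k$ partners. Applying the first inequality in \eqref{fact} $k$ times,
we then obtain $\lambda_{2k}^{J_0}(c_\tau)>0$.

Let $J=[(l-1)\tau,(l+2)\tau]$ with $l=\lfloor t/\tau\rfloor$. This window contains the last $k$ links
and no others. For large $N$, the probe and the last $k$ partners of an actual chain of this kind
with $d>\kappa$ form a $k$-chain for $J$, again with $d>\kappa$; the first $k$ partners stay away by
(ii). Different chains give different $k$-chains. Hence the image of $\lambda_{2k}^{J_0}\dd c$ under
this restriction is at most $\lambda_k^J\dd c$. The restriction $c_\tau^-$ of $c_\tau$ therefore
satisfies
\begin{equation}\label{reached}
\mathrm{Prob}\big(\lambda_k^J(c_\tau^-)=0\big)\le C\bar H ,
\end{equation}
with $C$ depending only on $k$ and $\Phi$.

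\step{Step 2: a point which is reached is not anisotropic.}
Let $v$ be the final velocity of the probe of $c_\tau^-$; it does not depend on $\tau$. We continue
this chain by a link at $(t,x)$. Such a link can be described by a unit vector $\sn$ and the incoming
velocity $w=s\sn+w^\perp$ of the partner, where $w^\perp\perp\sn$. The outgoing velocities are
\[
v'=v+(s-v\cdot\sn)\sn,\qquad w'=(v\cdot\sn)\sn+w^\perp .
\]
By our assumption on the deflection angle, null sets in $(w,\sn)$ and in $(w,b)$ correspond. Note
that $v'$ does not depend on $w^\perp$.

Choose $\sn,s$ and two vectors $w_1^\perp,w_2^\perp$, and let $w_i,w_i'$ be the corresponding
velocities. Choose also $k$ further links, with partner velocities $\hat w_p$, at times $t+\tau s_p'$,
where $0<s_1'<\dots<s_k'<1$. All these choices are random, with positive densities which do not depend
on $\tau$. We obtain two $(2k+1)$-chains $c^1,c^2$ in $J$ which differ only in the middle partner.
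Their last $k$ links form the same chain $c^+_\tau$.

Apply Proposition \ref{propFact} $k+1$ times from each end. If $D(c^i)<1$, then up to factors between
$(1-D(c^i))^{k+1}$ and its inverse,
\begin{equation}\label{twoways}
\lambda_{2k+1}(c^i)\approx\lambda_0(t,x,w_i)\,\Lambda^-
\qquad\text{and}\qquad
\lambda_{2k+1}(c^i)\approx\lambda_0(t,x,w_i')\,\Lambda^+ .
\end{equation}
Here $\Lambda^-$ is $\lambda_k(c_\tau^-)$ times the product of $\lambda_0$ over the incoming lines of
the last $k$ partners. Likewise $\Lambda^+$ is $\lambda_k(c_\tau^+)$ times the product of $\lambda_0$
over the outgoing lines of the first $k$ partners. Neither depends on $i$.

Now let $\tau\to0$. Then $D(c^i)\to0$ in probability, by \eqref{moment}. By Lemma \ref{lemLimit}(c)
and the continuity of translations in $L^1$, the values of $\lambda_0$ at $w_i$, at $w_i'$ and on the
incoming lines of the last $k$ partners converge in probability to the values of $f(t,x,\cdot)$ at
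$w_i$, $w_i'$ and $\hat w_p$. Abbreviate $f(t,x,\cdot)$ by $f$, and consider the two statements
\begin{equation}\label{swap}
f(w_1)>0\ \Rightarrow\ f(w_1')>0,\qquad\qquad f(w_1)f(w_2')=f(w_2)f(w_1').
\end{equation}
Let $\mathcal W$ be the event that $f(\hat w_p)>0$ for all $p$ and that one of these statements fails.
On $\mathcal W$ at least one $f(w_i)$ is positive. So if also $\lambda_k(c_\tau^-)>0$, then
$\Lambda^-$ is positive, and by \eqref{twoways} so is $\Lambda^+$, up to an event of vanishing
probability. But then \eqref{twoways} and $\lambda_0\le f$ give the first statement in \eqref{swap},
and \eqref{twoways} gives the second up to an error which tends to zero in probability. Therefore
\begin{equation}\label{exclusion}
\mathrm{Prob}\big(\mathcal W,\ \lambda_k(c_\tau^-)>0\big)\to0 .
\end{equation}

Let $\cN$ be the event that $(t,x)$ is anisotropic. We claim that on $\cN$ the event $\mathcal W$ has
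positive probability given $\cX$ and the choices of Step 1. Since $f\ne0$, the opposite would mean that
\eqref{swap} holds for almost all $(\sn,s,w_1^\perp,w_2^\perp)$. For almost every $\sn$, the first
statement shows that $w^\perp\mapsto f((v\cdot\sn)\sn+w^\perp)$ is not a null function. The second then
shows that $f(s\sn+w^\perp)$ is this function times a function of $s$. So $\sn$ is an eigenvector of the
covariance matrix. As this holds for almost every $\sn$, the matrix is scalar, and the claim follows.

The conditional probability just considered does not depend on $\tau$. Hence \eqref{exclusion} implies
that $\mathrm{Prob}(\cN,\lambda_k(c_\tau^-)>0)\to0$. Together with \eqref{reached}, this gives
\begin{equation}\label{aniso}
\mathrm{Prob}(\cN)\le C\bar H .
\end{equation}

\step{Step 3: the stress.}
By \eqref{entineq}, the particles with $|\tilde v_i|>K$ contribute at most $4H_N+\zeta_K$ to
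$N^{-1}\EE\sum|\tilde v_i|^2$, where $\zeta_K\to0$ as $K\to\infty$. The upper limit of the time average
of the stress in \eqref{stress} is therefore at most
\[
4\bar H+\EE\Big|\int(v-V_*)\cdot S_*(v-V_*)\,f(t,x,v)\,\dd v\Big| .
\]
On $\cN$ we bound the integral by \eqref{moment}. Off $\cN$, let $\rho$ and $\bar v$ be the mass and the
mean of $f(t,x,\cdot)$. Since $S_*$ is traceless, the integral is at most
$\rho|\bar v-V_*|^2\le2\fh$ in absolute value. Lemma \ref{lemLimit}(a) and \eqref{aniso} give the bound
$C_*\bar H$, where $C_*$ depends only on $k$ and $\Phi$.\QED

\subsection{Proof of Proposition \ref{propAbund}}

Take a compact set $\cK$ in the interior of $\mathcal B$, and a partition of it into small boxes with
null boundaries. A box with $\int_B\lambda_n<\zeta|B|$ is depleted for large $N$.

By Lemma \ref{lemCoord}, a parameter $c\in B$ lies in $B'$ unless, for some link $p$, one of its incoming
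lines or one of the lines $\ell(y_p,\pm\omega_p)$ comes within $(R_p-2)\eps$ of a particle. For $n=0$ the
line itself must come within $3\eps$. The images of $\dd c$ on $B$ under these lines have densities which
converge in $L^1$, since the maps converge in $C^1$ to submersions. By \eqref{shadow}, every weak limit of
the corresponding indicator $\beta$ is at most $\min\{1,\pi R_0^2\cD\}$. Hence
$|B'|\ge\int_B(1-D)\,\dd c-o(1)$.

Average Lemma \ref{lemIns} over $t_*$ and use Fatou's lemma. The result is
\[
\EE\sum_B\mathbf 1\Big\{\int_B\lambda_n<\zeta|B|\Big\}\Big(\int_B(1-D)\,\dd c\Big)_+
\le C(n,v_*)(\bar H+\zeta).
\]
Now refine the partition and use martingale convergence. Then let $\zeta\to0$, and let $\cK$ exhaust the
interior of $\mathcal B$.\QED

\subsection{Proof of Proposition \ref{propFact}}

The hypotheses of Proposition \ref{propRandom}, the form of \eqref{series}, and the objects $\dd c$, $d$
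and $D$ are unchanged by time reversal. So it suffices to treat the last link.

Fix a chain $c^\circ\in\cC_{n+1}(J)$ and a continuity value $\kappa'>\kappa$. Denote by $\lambda'$ the
densities which belong to $\kappa'$. We consider triples $(c,b',e)$ of the following kind. The $n$-chain
$c$ has last impact parameter $b$. The chain $c^+$ arises from $c$ by changing $b$ to $b'$ and adding the
link $e$, and $z$ is the incoming line of the new partner. Let $\dd e$ be the last factor of $\dd c^+$.

Let $\cO$ be a small neighborhood of the triple with $c^+=c^\circ$ and $b=b'$. Let $\psi\ge0$ be
continuous, with compact support in the part of $\cO$ where $z$ meets no line of $c$. That part is open
and has full measure in $\cO$.

Let $q$ be an even continuous probability density on $\RR^3$, positive at $0$ and supported in
$|h|\le\eta$. We take $\eta$ so small that the displacements in Lemma \ref{lemAmp}(a) are less than
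$(\kappa'-\kappa)\eps/10$. Let $q_\Gamma$ be the density of $\Gamma h$. It is even and does not depend on
$b$ or $b'$. We take $\cO$ so small that $q_\Gamma(b'-b)>0$ on it, and we put
\[
\dd\mu=\psi\,q_\Gamma(b'-b)\,\dd c\,\dd b'\,\dd e .
\]

\step{Step 1: switches are balanced.}
Call a kick of a particle a \emph{switch} if it keeps the coefficient in $[-1,1]^3$ and has one of two
effects. An \emph{attaching} switch turns an $n$-chain $c$, of which the particle is the probe, and a free
particle $z$ into an $(n+1)$-chain $c^+$ with the same first $n$ partners and with last partner $z$. A
\emph{detaching} switch does the opposite. In both cases the triple must lie in a lattice translate of the
support of $\psi$. A switch leaves all other trajectories in $J$ unchanged, and the kick by $-h$ is a switch
which undoes it.

We give a switch and its inverse the same two weights,
\[
\psi_1=\psi\,\mathbf 1\{d(c)>\kappa',\,d(z)>\kappa',\,d(c^+)>\kappa\},\qquad
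\psi_2=\psi\,\mathbf 1\{d(c)>\kappa,\,d(z)>\kappa,\,d(c^+)>\kappa'\}.
\]
Each clearance is evaluated in the configuration in which its chain is present. For $j=1,2$, let $I_j^+$ be
$\eps^2$ times the sum over all particles of $\int\psi_j\,q(h)\,\dd h$, the integral being taken over the
attaching switches. Define $I_j^-$ likewise with the detaching switches. These four quantities are bounded
by $C\eps^2$ times the number of particles in a bounded region.

Fix the fractional part of $t_*$. The possible windows $t_*+J$, of which there are at least
$L(T_2-T_1)-2$, have disjoint sets of active coefficients, because $T_2-T_1\le1/2$. For each window, condition
on the configuration at time $LT_1$, on the coefficients which are active in none of these windows, and on
those which are active in earlier ones. This determines the configuration at the beginning of the window.
By the chain rule, the conditional entropies of the active coefficients, relative to the uniform law, add up
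to at most $CN$. On average over $t_*$, this entropy is thus at most $CN/L$.

Let $\Psi$ be a continuous function of the local data with values in $[0,1]$. For each lattice point, toss a
coin whose probability of heads is the value of $\Psi$ with that point as spatial origin. Condition on these
$L^3$ coins as well. The average conditional entropy is then at most $\theta^2N$, where
$\theta^2=C/L+L^3/N\to0$.

We now let the active coefficients evolve in an auxiliary time $s$. Each particle proposes kicks at rate one,
with law $q$, and a proposal is accepted if it is a switch. This Markov process is reversible for the uniform
law. Let $g_s$ be the conditional density at time $s$, and let $\xi^{i,h}$ be the result of kicking particle
$i$ by $h$. Entropy dissipation gives
\[
\int_0^\infty\EE\sum_i\iint_{\rm switches}
\Big(\sqrt{g_s(\xi^{i,h})}-\sqrt{g_s(\xi)}\Big)^2q(h)\,\dd h\,\dd\mathbb P(\xi)\ \dd s\le\theta^2N .
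\]
Fix $s\le\theta$ at which the integrand is at most $\theta N$, and \emph{from now on evaluate $I_j^\pm$ at
that auxiliary time}. Sum the translates of $\psi_j$ over the lattice points which show heads, with the sign
$+$ for attaching and $-$ for detaching switches. The result is bounded and antisymmetric in
$(\xi,\xi^{i,h})$. So the Cauchy--Schwarz inequality yields
\begin{equation}\label{balanced}
\big|\EE\,\Psi(\cX_N)(I_j^+-I_j^-)\big|\le C\eps^2L^{-3}\sqrt{N\cdot\theta N}\le C\sqrt\theta\to0 .
\end{equation}

\step{Step 2: the auxiliary evolution does not change the limit.}
The evolved law still has entropy $O(N)$, and the configuration at the beginning of the window is the same.
So Lemma \ref{lemAC} applies to it. The expected number of particles which took part in a switch is at most
$(n+2)\theta N$. They have bounded speeds, and they form a union of clusters both before and after the
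evolution. Color them blue and all others red.

A red chain keeps its parameter. It also keeps its clearance, unless its skeleton comes within $3\eps$ of a
blue particle before or after the evolution. By \eqref{tube}, in a compact set the parameters for which this
happens have expected measure $O(\theta)$. Lemma \ref{lemAC}, applied to both laws, shows that such chains are
negligible. Hence the measures \eqref{occupation} and \eqref{chainmeasure} for the window $J$ have the same
limits as before.

We may also neglect the probes whose coefficient lies within $\eta\eps^n/\sigma$ of the boundary of the cube.
Indeed, different probes have different coefficients. At most $N$ coefficients are assigned to particles, and
the assignment is determined by our conditioning. Under the uniform law each of them is that close to the
boundary with probability $O(1/N)$. By \eqref{entineq}, the expected number of such coefficients is $o(N)$.

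\step{Step 3: the rates in the absence of obstacles.}
We shall prove that
\begin{align}
I_1^+&\ge\int(1-D(c^+))\,\lambda_n'(c)\lambda_0'(z)\,\dd\mu-o(1),&
I_1^-&\le\int\lambda_{n+1}(c^+)\,\dd\mu+o(1),\label{rateA}\\
I_2^-&\ge\int(1-D(c))\,\lambda_{n+1}'(c^+)\,\dd\mu-o(1),&
I_2^+&\le\int\lambda_n(c)\lambda_0(z)\,\dd\mu+o(1).\label{rateB}
\end{align}
First compute the effect of a kick as if only the $n+2$ particles concerned were present, and drop the
conditions on the clearances after the kick. This can only increase $I_j^\pm$.

For $I_j^-$, Lemma \ref{lemAmp}(b) shows that each chain $c^+$ contributes
$\eps^2(\int\psi\,q_\Gamma(b-b')\,\dd b+o(1))$. The sum converges to $\int\lambda_{n+1}\dd\mu$ if $j=1$, and to
$\int\lambda_{n+1}'\dd\mu$ if $j=2$.

For $I_j^+$, choose coordinates $h=(h',h_3)$ such that $\Gamma$ is invertible in $h'$. Let $X(t,h)$ be the
outgoing line of the probe of $c$ after the kick. It enters the range of $z$ at time $t$, with normal $\nu$, when
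\begin{equation}\label{hit}
X(t,h)-z(t)=\eps\nu .
\end{equation}
By Lemma \ref{lemAmp}(b) and (iii), the Jacobian $\Delta$ of the left side with respect to $(t,h')$ is bounded
away from zero. So if $\eta$ and $\cO$ are small, \eqref{hit} determines $(t,h')$ as a function of $z$ and
$\vartheta=(h_3,\nu)$, and
\begin{equation}\label{jac}
\dd h=\eps^2\,|(v_n-w_{n+1})\cdot\nu|\,|\Delta|^{-1}\dd\vartheta .
\end{equation}
The sum thus takes the form
\begin{equation}\label{kernel}
\eps^4\sum_{c}\sum_z\int K_N(c,z,\vartheta)\,\dd\vartheta ,
\end{equation}
where $K_N$ converges uniformly to a continuous function with compact support. In the limit, \eqref{hit} gives
$\dd z=|\Delta|\,\dd t\,\dd h'\,\dd w_{n+1}$. Hence \eqref{kernel} converges to
$\int\lambda_n'\lambda_0'\,\dd\mu$ if $j=1$, and to $\int\lambda_n\lambda_0\,\dd\mu$ if $j=2$. This proves the two
upper bounds.

\step{Step 4: the obstacles.}
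For the lower bounds in \eqref{rateA} and \eqref{rateB}, the clearances before the kick exceed $\kappa'$. The parts
of the skeleton covered by Lemma \ref{lemAmp}(a) move by less than $(\kappa'-\kappa)\eps$, and $z$ stays away from
$c$ by the choice of $\psi$. So a kick counted in Step 3 is lost only if an outside particle comes within
$\kappa\eps$ of a new part of the skeleton. The new parts are link $n$ with its outgoing lines and, for an attaching
kick, link $n+1$ with its outgoing lines.

By Lemma \ref{lemCoord}, the new part at link $p$ lies within $(R_p-4)\eps$ of the lines $\ell(y,\pm\omega)$. Here
$\omega$ is the new outcome, while the data $y$ may be frozen as follows. For link $n$ we take the data before the
kick, by Lemma \ref{lemAmp}(a). For link $n+1$ we take the data $y(c,z,\vartheta^\circ)$ which belong to any fixed
value $\vartheta^\circ$ in the range of $\vartheta$. To justify this, note that as $\vartheta$ varies, the point from
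which $X$ issues, the sphere on which its velocity lies, and the right side of \eqref{hit} vary by at most
$C(\eta+\mathrm{diam}\,\cO)\eps+o(\eps)$. By transversality, so do the data of link $n+1$. For small $\eta$ and $\cO$
this is less than $\eps/10$.

Color the clusters by independent fair coins. With probability at least $1/8$, the clusters concerned are red and a
given obstacle is blue. For each of the two links take a constant $R_0$ with $R_p-1\le R_0\le R_p$ on $\cO$. Let
$\beta$ be the indicator of the lines which come within $R_0\eps$ of a blue particle. The loss is then at most $8$
times the average over the colors of the sums of Step 3, restricted to red clusters, with the additional factor
$\sum\beta(\ell(y,\pm\omega))$.

Regard $\beta$ as a function of $(t,x,v)$. Write $\beta=\beta*\varrho+\tilde\beta$, where $\varrho$ is one of the
mollifiers of Lemma A.1 in the appendix. By \eqref{shadow},
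\[
\beta*\varrho\le\min\{1,\pi R_0^2\,\cD*\varrho\}+o(1)
\]
locally uniformly. The bound is continuous, so we can pass to the limit as in Step 3. We then shrink $\varrho$, using
dominated convergence and the fact that each line has an absolutely continuous law under $\mu$. The result is at most
the term with $D$ in \eqref{rateA} or \eqref{rateB}.

It remains to show that the terms with $\tilde\beta$ are \emph{negligible}, in the sense that they tend to zero in
probability when first $N\to\infty$ and then $\varrho$ shrinks. Put
\[
T_\chi\tilde\beta(y)=\int_{\Sp}\tilde\beta(\ell(y,\omega))\,\chi(\omega)\,\dd\omega .
\]
By Lemma A.1, this is negligible in $L^2_{\rm loc}(\dd y)$ for each $\chi\in L^1(\Sp)$. Since $|\tilde\beta|\le1$, the
same is true of $T^*(y)=\sup_\chi|T_\chi\tilde\beta(y)|$ if $\chi$ ranges over a compact subset of $L^1(\Sp)$. The
function $T^*$ is determined by $\xi$ and the blue particles. The image of $\dd c$ under $c\mapsto y_n$ has bounded
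density on compact sets, by Lemma \ref{lemCoord}. So Lemma \ref{lemAC} shows that
\begin{equation}\label{negl}
\eps^2\sum_{\rm red}T^*(y_n)\quad\text{is negligible,}
\end{equation}
whether the sum runs over $n$-chains or over $(n+1)$-chains in a compact set. There are three kinds of terms. In
applying Lemma \ref{lemAC} to them we may assume that $\eps^2$ times the number of particles in the region concerned
is bounded, since this quantity is tight.

\smallskip
(A) \emph{Detaching kicks, link $n$.} By Lemma \ref{lemAmp}(b), the image of $\psi\,q\,\dd h$ under $h\mapsto\pm\omega$
has a density which lies, up to $o(1)$, in a fixed compact subset of $L^1(\Sp)$. So \eqref{negl} applies.

\smallskip
(B) \emph{Attaching kicks, link $n+1$.} In the same way, the integral over $\vartheta$ in \eqref{kernel} is bounded by
$T^*(y(c,z,\vartheta^\circ))+o(1)$. We average this bound over $\vartheta^\circ$ and call the result $\phi(c,z)$.

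For fixed $h$, formula \eqref{flux} for the kicked potential shows that $\dd c\,\dd z$, restricted to the pairs which
form a chain $c^+$, equals $(1+o(1))\eps^2\dd c^+$. Integrate over $h$ and use \eqref{jac}. It follows that the image
of $\dd c\,\dd z\,\dd\vartheta^\circ$ under $y$ has bounded density. Thus $\iint\phi\,\dd c\,\dd z$ is negligible. By
Lemma \ref{lemAC} for the $n$-chains, so is $\int\eps^2\sum_{c\ \rm red}\phi(c,z)\,\dd z$. The integrand here does not
depend on the red free particles. By Lemma \ref{lemAC} for the $0$-chains,
$\eps^4\sum_{c,z\ \rm red}\phi(c,z)$ is negligible.

\smallskip
(C) \emph{Attaching kicks, link $n$.} Here the outcome is essentially dictated by $z$, and the cancellation comes from
the sum over $c$. Fix $\vartheta$ and let $\omega_c(z)$ be the outcome determined by \eqref{hit}. Set
\[
\phi_\vartheta(z)=\eps^2\sum_{c\ {\rm red},\ d(c)>\kappa'}K_N(c,z,\vartheta)\,
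\tilde\beta\big(\ell(y_n(c),\pm\omega_c(z))\big).
\]
We claim that $\int\phi_\vartheta^2\,\dd z$ is negligible. Expand it as a sum over pairs $c,\hat c$.

In the limit, the outgoing rays $\ell(y_n(c),\omega)$ sweep out a quadratic cone in space-time with apex at link $n$.
The line $z$ crosses this cone transversally, and $\omega_c(z)$ is the direction of the crossing point. Cones with
different apexes intersect in a set of dimension at most two. For such a pair, almost every line $z$ which crosses both
cones therefore does so at different times. The two crossing points can then be moved independently, so that
$z\mapsto(\omega_c(z),\omega_{\hat c}(z))$ is a submersion almost everywhere.

The maps for finite $N$ converge in $C^1$. Hence, on a compact set of pairs with different apexes, the images of
$K_N(c,z,\vartheta)K_N(\hat c,z,\vartheta)\,\dd z$ lie, up to $o(1)$ in total variation, in a compact subset of
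$L^1(\Sp\times\Sp)$. They can thus be approximated uniformly by bounded linear combinations of finitely many products
$\chi\otimes\hat\chi$. Each product contributes $T_\chi\tilde\beta(y_n(c))\,T_{\hat\chi}\tilde\beta(y_n(\hat c))$, and the
sum of these is negligible by \eqref{negl}. The pairs with nearly equal apexes have arbitrarily small total weight, by
Lemma \ref{lemLimit}(b). This proves the claim.

The function $\int|\phi_\vartheta|\,\dd\vartheta$ depends on the red free particles only through the list of chains with
$d>\kappa'$, which takes at most $2^N$ values. Lemma \ref{lemAC} for the $0$-chains shows that
$\eps^2\sum_{z\ \rm red}\int|\phi_\vartheta(z)|\,\dd\vartheta$ is negligible. The proof of \eqref{rateA} and \eqref{rateB}
is complete.

\step{Step 5: conclusion.}
The quantities $I_j^\pm$ are uniformly integrable. Along a subsequence they converge in law jointly with $\cX_N$. Their
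law does not depend on $\Psi$ except through the choice of $s$. To remove this dependence, take $s$ uniformly
distributed in $[0,\theta]$; all the estimates above remain valid. By \eqref{balanced}, the limits of $I_j^+$ and $I_j^-$
then have the same conditional expectation given $\cX$. So in each of \eqref{rateA} and \eqref{rateB}, the integral on the
left is almost surely at most the integral on the right.

Let $\psi$ run through a countable dense family. We obtain, almost everywhere in $\cO$,
\[
(1-D(c^+))\,\lambda_n'(c)\lambda_0'(z)\le\lambda_{n+1}(c^+),\qquad
(1-D(c))\,\lambda_{n+1}'(c^+)\le\lambda_n(c)\lambda_0(z).
\]
For almost every $c^+$, the functions $\lambda_n(c)$, $\lambda_n'(c)$ and $D(c)$ of $b$ are approximately continuous at
$b=b'$. So the inequalities hold with $b=b'$, in which case $D(c)\le D(c^+)$. Countably many of the neighborhoods used
cover $\cC_{n+1}(J)$. Finally let $\kappa'\downarrow\kappa$, so that $\lambda'\uparrow\lambda$. This gives
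\eqref{fact}.\QED

\section*{Appendix}

\subsection*{A.1\ \ The balance law and the virial term}

We use the original units. Let $\mathsf F_i$ be the force which the other particles exert on particle $i$. Since $(V,P)$
solves \eqref{euler},
\[
\frac{\dd}{\dd t}\tilde v_i=\mathsf F_i-\delta^3\nabla U+\nabla P-(\tilde v_i\cdot\nabla)V .
\]
Multiply by $\tilde v_i$ and sum over $i$. We have $\sum v_i\cdot\mathsf F_i=-\dot W$, and
$-\sum V(t,x_i)\cdot\mathsf F_i$ is the last term of \eqref{balance}. Furthermore
$\tilde v_i\cdot\nabla P=\frac{\dd}{\dd t}P(t,x_i)-(\partial_t+V\cdot\nabla)P$. This proves \eqref{balance}.

Because $s|\Phi'|\le C(1+\Phi)$, the last term of \eqref{balance} is at most $C\delta(W+N_2)$, where $N_2$ is the number of
pairs at distance at most $a$. Let $N_1$ be the number of particles which belong to such a pair. Divide the torus into cubes
with side between $a/8$ and $a/4$, and let $n_Q$ count these particles in the cube $Q$. Two particles in the same cube
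contribute at least $\Phi(1/2)$ to $W$. Hence
\[
N_2\le C\sum_Qn_Q^2\le C(N_1+W).
\]
Now $\EE W\le N\cH$. Moreover $\EE N_1=o(N)$, uniformly on bounded time intervals, by Lemma \ref{lemFew} for a window of
length zero. This is the bound used in the proof of Theorem \ref{thmEuler}.

\subsection*{A.2\ \ Averages over spheres of velocities}

\noindent{\sc Lemma A.1}\ \textit{There is a sequence of mollifiers $\varrho$ in $(t,x,v)$, with supports shrinking to the
origin, with the following property. Let $\chi\in L^1(\Sp)$, and let $\mathcal Y$ be a compact set of data $y=(t,x,v,w)$ with
$v\ne w$ and $t$ in the interior of $J$. Then
\[
\|T_\chi(\beta-\beta*\varrho)\|_{L^2(\mathcal Y)}\to0,
\]
uniformly over all functions $0\le\beta\le1$ which are constant along the lines of a $C^1$ force with $|G|\le1$.}

\proofof{Lemma A.1}
We use the following averaging lemma of DiPerna and Lions \cite{DL}. If $g,g_0,g_1\in L^2(\RR\times\RR^3\times\RR^3)$ satisfy
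$(\partial_t+v\cdot\nabla_x)g=g_0+\nabla_v\cdot g_1$, and if $\phi\in C_c^\infty(\RR^3)$, then
\[
\Big\|\int g\,\phi\,\dd v\Big\|_{H^{1/4}(\RR\times\RR^3)}\le C_\phi\big(\|g\|_2+\|g_0\|_2+\|g_1\|_2\big).
\]
For fixed $(t,x)$ and fixed $|v-w|$, the operator $T_\chi$ is a convolution in velocity with a dilate of the measure
$\chi\,\dd\omega$. The Fourier transform of this measure vanishes at infinity. Let $\varrho_1$ be a mollifier in $v$ alone.
After a cutoff, Plancherel's theorem shows that $T_\chi(\beta-\beta*\varrho_1)\to0$ in $L^2(\mathcal Y)$ as $\varrho_1$
shrinks, uniformly in $\beta$.

Next, $(\partial_t+v\cdot\nabla_x)\beta=-\nabla_v\cdot(G\beta)$. For fixed $\varrho_1$, the averaging lemma therefore bounds
$\beta*\varrho_1$ locally in $H^{1/4}$ with respect to $(t,x)$, uniformly in $\beta$ and locally uniformly in $v$. So a
sufficiently narrow mollifier $\varrho_2$ in $(t,x)$ changes $\beta*\varrho_1$ by arbitrarily little in $L^2$ on a given compact
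set. Take $\varrho=\varrho_2\otimes\varrho_1$ along a diagonal sequence.\QED

\end{document}
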